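\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Harish-Chandra modules for the affine Yangian]{Harish-Chandra modules for the affine Yangian and the quantum toroidal algebra of $\mathfrak{gl}_1$}
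\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible modules with finite dimensional weight spaces for the affine Yangian of $\mathfrak{gl}_1$, for all values of its parameters. Apart from highest and lowest weight modules, there are only the vector representations and, for some rational ratios of the parameters, one further family whose weight multiplicities are rational Catalan numbers. We deduce the same classification for quantum toroidal $\mathfrak{gl}_1$ whenever its parameters generate a torsion-free group.
\end{abstract}
\maketitle

\tableofcontents

\noindent{\bf Notations:}
\begin{itemize}
\item The ground field is $\C$, with $\ii=\sqrt{-1}$. We put $\N=\{1,2,\dots\}$ and $\Z_+=\N\cup\{0\}$.
\item $h=(h_1,h_2,h_3)$ is a triple with sum zero, $\sigma_2=h_1h_2+h_1h_3+h_2h_3$ and $\sigma_3=h_1h_2h_3$.
\item $g(w)=\prod_i(w-h_i)$ and $\zeta(w)=w^{-1}\prod_i(w+h_i)=w^2+\sigma_2+\sigma_3/w$.
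\item $\varsigma(w)=\sinh(w/2)/(w/2)$. This entire function has simple zeros, located at $2\pi\ii\Z\setminus\{0\}$.
\item $\Sym$ is the sum over all permutations of the variables or indices involved.
\end{itemize}

\section{Introduction}
Mathieu \cite{M} proved, as Kac had conjectured, that an irreducible module for the Virasoro algebra with finite dimensional weight spaces is a highest weight module, a lowest weight module or a module of the intermediate series. Theorems of this kind are now known for many Lie algebras. Su \cite{Su} treated $\mathcal W_{1+\infty}$, the central extension of the algebra of differential operators on the circle. Billig and Futorny \cite{BF} treated vector fields on a torus. Loop versions are due to Savage \cite{Sav} and to Sharma, Chakraborty, Pandey and Eswara Rao \cite{SCPR}.

The enveloping algebra of $\mathcal W_{1+\infty}$ is the member $h=(1,-1,0)$ of a family $Y=Y_h$, the affine Yangian of $\mathfrak{gl}_1$ \cite{AS,T}. This family came out of the work of Schiffmann--Vasserot \cite{SV} and Maulik--Okounkov \cite{MO} on instanton moduli spaces and $\mathcal W$-algebras. Its trigonometric version is the quantum toroidal algebra $\E$ of $\mathfrak{gl}_1$, also known as the elliptic Hall algebra \cite{Mi,FFJMM,Ne}.

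Highest weight modules with finite dimensional weight spaces were described for $\E$ in \cite{Mi} and for $Y$ in \cite{T}. Many of them are built from the vector representations \cite{FFJMM,T}, which have neither a highest nor a lowest weight. See also \cite{FM} for recent work on thin modules for quantum toroidal $\mathfrak{gl}_n$. As far as we know, the analogue of Mathieu's theorem has not been proved for $\E$, nor for $Y$ at any $h$ with $\sigma_3\neq0$. Here we prove it for $Y$ at every $h$, and for $\E$ under a condition which includes the usual generic one.

We start from the method of \cite{SCPR}. There the finiteness of weight spaces forces the coordinate ring of the loop algebra to act through a cofinite ideal, and the module turns out to be irreducible over a smaller algebra. If the constant function acts non-trivially, a uniformly bounded module then has the form (Laurent polynomials)$\,\otimes\,U$ with $\dim U<\infty$. Although $Y$ is not a loop algebra, its generators are indexed by a polynomial ring, and each of these steps has a counterpart for $Y$. Cofinite ideals are also what allows us to pass from $\E$ to $Y$.

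In \cite{SCPR} only one evaluation point survives, the underlying reason being that a tensor product of two non-trivial uniformly bounded modules has infinite dimensional weight spaces. For $Y$ this suggests that only single vector representations survive. That is true for generic $h$, but not for all $h$, and a further argument is needed. We show that the algebra acting on $U$ has at most one normalised trace. This determines the character of $U$ as a formal series, and we then find out when the series can be a character.

Several ingredients are borrowed. The uniqueness of the trace rests on a theorem of Etingof and Schedler \cite{ES}, who use Poisson traces in the same way to bound numbers of finite dimensional modules. Our algebra $\A$ is a shifted Yangian which interpolates spherical rational Cherednik algebras (see \cite{KN,EKR}), and traces on it appear in \cite{GA}. Theorem \ref{param} is thus a complex rank analogue of the classification of Berest, Etingof and Ginzburg \cite{BEG}. The passage from $\E$ to $Y$ adapts a construction of Gautam and Toledano Laredo \cite{GTL}.

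\subsection{Organisation of the paper}
Section \ref{basics} contains the definitions. In Section \ref{cusp} we recall the vector representations $V_i(u)$ and the Catalan modules $C(u)$, and prove that they exhaust the irreducible cuspidal modules. In Section \ref{noncusp} we show that the remaining modules have a highest or a lowest weight. Section \ref{appl} transfers the classification to $\E$ (Theorem \ref{tor}). For the Yangian we obtain:

\begin{thm}\label{main}
Let $h$ be arbitrary, and let $V$ be an irreducible $Y_h$-module with finite dimensional weight spaces. Then $V$ is a highest weight module, a lowest weight module, or one of the following:
\begin{itemize}
\item a vector representation $V_i(u)$, where $h_i\ne0$ and $u\in\C$;
\item a Catalan module $C(u)$, $u\in\C$, where up to order $h=(a\varepsilon,b\varepsilon,-(a+b)\varepsilon)$ with $\varepsilon\neq0$ and coprime integers $a,b\ge2$.
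\end{itemize}
These modules are irreducible. Their weight spaces have dimension $1$ and $\frac1{a+b}\binom{a+b}{a}$ respectively.
\end{thm}

\section{Basics}\label{basics}
For two sequences $\xi,\eta$ in an algebra put
\begin{align*}
\nabla_{ij}(\xi,\eta)={}&[\xi_{i+3},\eta_j]-3[\xi_{i+2},\eta_{j+1}]+3[\xi_{i+1},\eta_{j+2}]-[\xi_i,\eta_{j+3}]\\
&+\sigma_2\big([\xi_{i+1},\eta_j]-[\xi_i,\eta_{j+1}]\big).
\end{align*}
The algebra $Y=Y_h$ has generators $e_j,f_j,\psi_j$ $(j\in\Z_+)$ and the relations \cite{T}
\begin{gather}
[\psi_i,\psi_j]=0,\qquad [e_i,f_j]=\psi_{i+j},\tag{Y1}\\
\psi_0,\psi_1\text{ are central},\qquad[\psi_2,e_j]=2e_j,\qquad[\psi_2,f_j]=-2f_j,\tag{Y2}\\
\nabla_{ij}(\xi,e)=\sigma_3(\xi_ie_j+e_j\xi_i)\qquad(\xi=e,\psi),\tag{Y3}\\
\nabla_{ij}(\xi,f)=-\sigma_3(\xi_if_j+f_j\xi_i)\qquad(\xi=f,\psi),\tag{Y4}\\
\Sym_{i,j,k}\,[\xi_i,[\xi_j,\xi_{k+1}]]=0\qquad(\xi=e,f).\tag{Y5}
\end{gather}
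It does not depend on the order of the $h_i$. The case $i=0$ of (Y3) and (Y4) gives
\begin{equation}\label{psi3}
[\psi_3,e_j]=6e_{j+1}+2\sigma_3\psi_0e_j,\qquad[\psi_3,f_j]=-6f_{j+1}-2\sigma_3\psi_0f_j.
\end{equation}

For a polynomial $\Phi$ define $e[\Phi]$ by linearity from $e[z_1^{j_1}\cdots z_r^{j_r}]=e_{j_1}\cdots e_{j_r}$, and likewise $f[\Phi]$ and $\psi[\Phi]$. The relations among the $e_j$ say that
\begin{equation}\label{ee}
e[g(z_1-z_2)S]=0,\qquad e[(z_1-2z_2+z_3)S]=0
\end{equation}
for symmetric $S$ in two and three variables respectively. Put $\psi(z)=1+\sigma_3\sum_j\psi_jz^{-j-1}$. If $\sigma_3\ne0$, a comparison of powers of $z$ shows that the relations between $\psi$ and $e$ in (Y2), (Y3) amount to
\begin{equation}\label{pe}
\psi(z)\,e[g(z-\cdot)\phi]=-e[g(\cdot-z)\phi]\,\psi(z)
\end{equation}
for all polynomials $\phi$ in one variable.

We use two changes of generators. For $c\in\C$, the \emph{shift} $\xi_j\mapsto\xi[(z-c)^j]$, where $\xi=e,f,\psi$, is an automorphism of $Y$. For $s\ne0$, the \emph{rescaled} elements $s^{j-1}e_j$, $s^{j-1}f_j$, $s^{j-2}\psi_j$ identify $Y_h$ with $Y_{sh}$.

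\begin{definition}
A $Y$-module is a Harish-Chandra module if $\psi_2$ is diagonalisable with finite dimensional eigenspaces. These are the weight spaces, and the set of eigenvalues is the support. Such a module is \emph{cuspidal} if $e_0$ and $f_0$ act injectively.
\end{definition}

If $V$ is an irreducible Harish-Chandra module, then $\psi_0,\psi_1$ act by scalars and $V=\bigoplus_{n\in\Z}V_n$, where $\psi_2$ acts on $V_n$ by $2n$ plus a fixed constant. If $V$ is also cuspidal, all $V_n$ have the same dimension and $e_0,f_0$ are bijective.

\begin{lemma}\label{dich}
On an irreducible $Y$-module, each of $e_0,f_0$ is injective or locally nilpotent.
\end{lemma}
\begin{proof}
By \eqref{psi3} and (Y1), $Y$ is generated by $e_0,f_0,\psi_3$. Since $[e_0,[e_0,e_1]]=0$, the operator $(\ad e_0)^3$ kills these generators, so $\ad e_0$ is locally nilpotent on $Y$. Hence the vectors killed by a power of $e_0$ form a submodule. The same holds for $f_0$.
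\end{proof}

\section{Cuspidal $Y$-modules}\label{cusp}
\subsection{Some known modules}
The difference operators below are well known; see \cite{FFJMM,T,KN}. We include a verification in our normalisation.

Let $h_1\ne0$ and $a\in\N$. Choose a coset of $h_1\Z^a$ in $\C^a$ on which $x_k\ne x_l$ for $k\ne l$, and take a basis $v_x$ indexed by this coset. With $\epsilon_k$ the standard basis of $\Z^a$, put
\begin{align}
e_jv_x&=\sum_kx_k^j\prod_{l\ne k}\frac{x_k-x_l-h_2}{x_k-x_l}\,v_{x+h_1\epsilon_k},\label{de}\\
f_jv_x&=-h_1^{-2}\sum_k(x_k-h_1)^j\prod_{l\ne k}\frac{x_k-x_l+h_2}{x_k-x_l}\,v_{x-h_1\epsilon_k},\label{df}\\
\psi(z)v_x&=\prod_l\frac{(z-x_l-h_2)(z-x_l-h_3)}{(z-x_l)(z-x_l+h_1)}\,v_x.\label{dp}
\end{align}
Each factor in \eqref{dp} equals $1+h_2h_3/((z-x_l)(z-x_l+h_1))$. So the eigenvalues of the $\psi_j$ are polynomials in $x,h_2,h_1^{\pm1}$, and this defines them also when $\sigma_3=0$. In particular
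\begin{equation}\label{low}
\psi_0=0,\qquad\psi_1=a/h_1,\qquad\psi_2v_x=\Big(2h_1^{-1}\sum_kx_k-a\Big)v_x.
\end{equation}

\begin{prop}\label{gklo}
These formulas define a $Y$-module.
\end{prop}
\begin{proof}
We may assume that $h$ and $x$ are generic. Replacing $x_k$ by $x_k+h_1$ multiplies \eqref{dp} by $-g(x_k-z)/g(z-x_k)$, which gives \eqref{pe}.

Consider $[e_i,f_j]$. If $x_k$ is raised and $x_l$ is lowered, with $k\neq l$ and $w=x_k-x_l$, then in either order the pair $k,l$ contributes $(w-h_2)(w+h_1-h_2)/(w(w+h_1))$. So the off-diagonal entries vanish. The diagonal terms are the residues of $\sigma_3^{-1}z^{i+j}\psi(z)$ at the points $x_k$ and $x_k-h_1$, and they add up to $\psi_{i+j}$.

A matrix entry of $e[\Phi]$ is a sum over the orders in which certain points $x_k+mh_1$ are used. Raising $x_l$ multiplies the coefficient of a later step at $x_k$, $k\neq l$, by $w(w+h_3)/((w-h_1)(w-h_2))$, where $w=x_k-x_l$. This is $\zeta(w)$ times an even function. Points with the same $k$ must be used in order of increasing $m$, and $\zeta(-h_1)=0$. Hence the entry is a multiple of a value of
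\[
\Sym\Big(\Phi\prod_{i<j}\zeta(z_{ij})\Big),\qquad z_{ij}=z_i-z_j.
\]
As $g\zeta$ is odd, the first relation in \eqref{ee} follows.

For the second take $\Phi=z_1-2z_2+z_3$, and expand in powers of $\sigma_3$ using $\zeta(w)=w^2+\sigma_2+\sigma_3/w$. Odd powers cancel under $z_1\leftrightarrow z_3$. The term without $\sigma_3$ vanishes because $\Sym\Phi=0$. The coefficient of $\sigma_3^2$, multiplied by $z_{12}z_{13}z_{23}$, is the antisymmetrisation of $\Phi\sum_{i<j}(z_{ij}^3+\sigma_2z_{ij})$. It vanishes, since no non-zero alternating translation invariant polynomial in three variables is homogeneous of degree $2$ or $4$.

The substitution $x_k\mapsto h_1-x_k$ turns $f_j$ into $-h_1^{-2}(-1)^je_j$ and $\psi(z)$ into $\psi(-z)$. This gives the relations for $f$.
\end{proof}

For $a=1$ and the coset $u+h_1\Z$ we get the \emph{vector representation} $V_1(u)$. It is clearly irreducible and cuspidal. Permuting the $h_i$ gives $V_2(u)$ and $V_3(u)$.

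Now let $h=(a\varepsilon,b\varepsilon,-(a+b)\varepsilon)$, with $a,b\in\N$ coprime and $\varepsilon\neq0$. Take
\[
x_k=u+(k-1)h_2+\lambda_kh_1,\qquad\lambda\in\Z^a,
\]
and write $v_\lambda$ for $v_x$. The \emph{Catalan module} $C(u)$ is the span of the $v_\lambda$ with
\begin{equation}\label{cyl}
\lambda_1\ge\lambda_2\ge\dots\ge\lambda_a\ge\lambda_1-b.
\end{equation}
It is the Yangian counterpart of the finite dimensional modules of \cite{BEG}.

\begin{prop}\label{cat}
$C(u)$ is an irreducible cuspidal module, and its weight spaces have dimension $\frac1{a+b}\binom{a+b}a$.
\end{prop}
\begin{proof}
Rescale so that $\varepsilon=1$. Since $x_k-x_l\equiv(k-l)b\pmod a$, no denominator vanishes. For $k\neq l$, the equality $x_k-x_l=b$ holds exactly when $k=l+1$ and $\lambda_k=\lambda_l$, or $(k,l)=(1,a)$ and $\lambda_1=\lambda_a+b$. So a step in \eqref{de} or \eqref{df} which starts in the region \eqref{cyl} has zero coefficient exactly when it leaves the region. Thus $C(u)$ is a submodule.

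In the group ring $\bigoplus_{c\in\C}\Z\delta^c$, which is a domain, the divisor of \eqref{dp} is $-(1-\delta^{h_2})(1-\delta^{h_3})\sum_l\delta^{x_l}$. It determines the set $\{x_l\}$, and hence $\lambda$. So every submodule is spanned by basis vectors. Steps inside \eqref{cyl} join any $\lambda$ to a constant sequence, and join any two constant sequences. Therefore $C(u)$ is irreducible.

The matrices of $e_0$ and $f_0$ do not depend on $u$, so take $u=a-(a-1)b$. Then $x_a-h_1=0$ when $\lambda_a=0$. Hence the span $C_+$ of the $v_\lambda\in C(u)$ with $\lambda_a\ge0$ is stable under all generators except $f_0$. On $C_+$ we have $[e_0,f_1]=1$, and $f_1$ is locally nilpotent. So $C_+=\C[e_0]\otimes U_{a,b}$, where $U_{a,b}$ is the kernel of $f_1$ on $C_+$.

Grade $C_+$ by $\sum\lambda_k$. Its Hilbert series is $(1-q^a)^{-1}$ times the generating function of partitions in an $(a-1)\times b$ box. So the Hilbert series of $U_{a,b}$ is
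\begin{equation}\label{qcat}
\prod_{j=1}^{a-1}\frac{1-q^{b+j}}{1-q^{j+1}}.
\end{equation}
Letting $q\to1$ gives $\dim U_{a,b}=\frac1{a+b}\binom{a+b}a$. Translation of $\lambda$ by $(1,\dots,1)$ commutes with $e_0$, and a power of it moves any weight space onto a weight space of $C_+$ of large degree. This gives the multiplicities and the injectivity of $e_0$. The bijection $\lambda\mapsto(-\lambda_a,\dots,-\lambda_1)$ turns $f_0$ into a non-zero multiple of $e_0$, so $f_0$ is injective too.
\end{proof}

\subsection{Reduction to a finite dimensional problem}
\begin{lemma}\label{level}
On an irreducible cuspidal module, $\psi_0=0$ and $\psi_1\ne0$.
\end{lemma}
\begin{proof}
Put $J=[e_1,e_0]$ and $J'=[f_1,f_0]$. By (Y1), (Y2) and (Y5), both commute with $e_0$, and
\[
[J,f_0]=0,\qquad[J,f_1]=2e_0,\qquad[J,J']=2\psi_0.
\]
So $[Je_0^{-2},J'e_0^2]=2\psi_0$ on $V_0$, and taking the trace gives $\psi_0=0$. If $\psi_1=0$, then $f_1$ commutes with $e_0$ and $[Je_0^{-2},f_1e_0]=2$ on $V_0$, which is impossible.
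\end{proof}

After rescaling we may therefore assume $\psi_1=1$. We now drop the generator $f_0$ and let the parameters vary.

Let $R=\C[h_1,h_2]$. Let $\A$ be the $R$-algebra with generators $e_j$ $(j\ge0)$ and $f_j,\psi_j$ $(j\ge1)$, subject to $\psi_1=1$ and to those relations (Y1)--(Y5) which do not involve $f_0$, with $\psi_0$ read as $0$. A module \emph{at $h$} is one on which $R$ acts by evaluation at $h$. Put
\[
t=e_0,\qquad\partial=-f_1,\qquad H=\tfrac12\psi_2-t\partial,
\]
so that $[\partial,t]=1$. Let $\B$ be the centraliser of $t$ and $\partial$ in $\A$. It contains $H$.

The algebra $\A$ is generated by $e_0,f_1,\psi_3$, and $[f_1,[f_1,f_2]]=0$. As in Lemma \ref{dich}, the commuting derivations $\ad t$ and $\ad\partial$ are locally nilpotent. So we can define
\begin{equation}\label{proj}
\pi(y)=\sum_{i,j\ge0}\frac{(-1)^i}{i!\,j!}\;t^i\,\big((\ad\partial)^i(\ad t)^jy\big)\,\partial^j\qquad(y\in\A).
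\end{equation}
The commutators of $\pi(y)$ with $t$ and $\partial$ telescope to zero. Hence $\pi$ is a projection onto $\B$. Induction on the order of nilpotence in \eqref{proj} gives $\A=\sum_{i,j}t^i\B\partial^j$.

\begin{prop}\label{red}
Let $V$ be an irreducible cuspidal module with $\psi_1=1$. After a shift by any $c$ outside a countable set, the following hold.
\begin{enumerate}
\item $V$ is irreducible over $\A$, and the action of $\A$ determines that of $f_0$.
\item $V\cong t^\nu\C[t^{\pm1}]\otimes U$ for some $\nu\in\C$ and some finite dimensional irreducible $\B$-module $U$. Here $t,\partial$ act on the first factor and $\B$ on the second.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\theta_n$ be the operator $-\frac16\ad\psi_3$ on the finite dimensional space $\Hom(V_n,V_{n-1})$. By \eqref{psi3}, $f[\phi]=\phi(\theta_n)f_0$ on $V_n$. Thus $\phi\mapsto f[\phi]|_{V_n}$ vanishes on the cofinite ideal generated by the characteristic polynomial of $\theta_n$.

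A shift by $c$ replaces $\theta_n$ by $\theta_n-c$. For $c$ outside a countable set, all the $\theta_n$ become invertible. Then on $V_n$ the operator $f_0=\theta_n^{-1}f_1$ is a linear combination of the $f_j$ with $j\ge1$. This proves (1).

Let $\nu$ be an eigenvalue of $t\partial$ on $V_0$, and let $U=\ker(t\partial-\nu)\subseteq V$. This is a graded subspace stable under $\B$. The spaces $t^{-n}(U\cap V_n)$ lie in distinct eigenspaces of $t\partial$ on $V_0$, so $\dim U<\infty$. If $U'\neq0$ is a $\B$-submodule of $U$, then $\bigoplus_{k\in\Z}t^kU'$ is an $\A$-submodule, because $\partial t^kv=(\nu+k)t^{k-1}v$ for $v\in U$. By (1) it equals $V$, and so $U'=U$. This proves (2).
\end{proof}

\subsection{Uniqueness of the trace}
We compare $\A$ with a Poisson algebra. Give $\C[x,y]$ the bracket $\{y,x\}=1$ and put $D=xy$, so that
\[
\{x^kD^i,x^lD^j\}=(il-jk)\,x^{k+l}D^{i+j-1}.
\]
Let $\nn=\bigoplus_{k\geq1}\nn_k$ be the Lie algebra with generators $e_j\in\nn_1$ and with the relations (Y3), (Y5) for $\xi=e$ at $h=0$. Statements like the next lemma are known (compare \cite{AS,T}); we give a direct proof.

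\begin{lemma}\label{nil}
The assignment $e_j\mapsto xD^j$ defines an isomorphism $\nn\to x\C[x,D]$.
\end{lemma}
\begin{proof}
The formula above shows that the map is well defined and onto. The derivation $\delta:e_j\mapsto e_{j+1}$ of $\nn$ corresponds to multiplication by $kD$ on $x^k\C[D]$. Let $k\ge2$, and assume that $\nn_l\cong x^l\C[D]$ for $l<k$. It suffices to show that $\dim\nn_k/\delta\nn_k\le1$. Indeed, $\nn_k$ is graded by the sum of the indices, so it is then a cyclic $\C[\delta]$-module, and it maps onto a free one.

Let $\phi$ be a linear form on $\nn_k/\delta\nn_k$. For $l<k$ put $X_l(u)=x^l\exp(uD)\in\nn_l[[u]]$. Then $\delta X_l=lX_l'$, and $[X_l(u),X_m(v)]=(mu-lv)X_{l+m}(u+v)$ if $l+m<k$. For $l+m=k$, the vanishing of $\phi$ on $\delta\nn_k$ gives
\[
\phi([X_l(u),X_m(v)])=c_l(mu-lv)
\]
for power series $c_l$ with $c_m(-w)=-c_l(w)$. Since $\nn_k=[\nn_1,\nn_{k-1}]$, the series $c_1$ determines $\phi$.

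\noindent{\bf Claim:} $c_1(w)$ is a scalar multiple of $w$.

For $k=2$, the series $c_1$ is odd and (Y3) gives $c_1'''=0$. For $k=3$, relation (Y5) gives $\sum_ic_1(w_i)=0$ whenever $w_1+w_2+w_3=0$. The claim follows in both cases.

Let $k\ge4$ and $l_1+l_2+l_3=k$ with $l_i\in\N$. Put $w_i=ku_i-l_i(u_1+u_2+u_3)$. The Jacobi identity for the $X_{l_i}(u_i)$ gives
\begin{equation}\label{jac}
\sum_{\rm cyclic}(l_3w_2-l_2w_3)\,c_{l_1}(w_1)=0\qquad\text{when }w_1+w_2+w_3=0.
\end{equation}
Its linear part says that $(c_{l_i}(0))_i$ is proportional to $(l_i)_i$. So $c_2(0)=2c_1(0)$ and $c_{k-2}(0)=(k-2)c_1(0)$. These add up to zero, whence $c_1(0)=0$.

Suppose that $w^r$ occurs in $c_1$, with $r\ge2$. Then \eqref{jac} for $(1,1,k-2)$ gives
\[
(w_1+(k-1)w_2)w_1^r-(w_2+(k-1)w_1)w_2^r=(w_1-w_2)(w_1+w_2)^r.
\]
The coefficient of $w_1^rw_2$ gives $r=k$. That of $w_1^{r-1}w_2^2$ then gives $r(r-3)=0$, a contradiction.
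\end{proof}

Assign degrees $|e_j|=2j+1$, $|f_j|=2j-1$, $|\psi_j|=2j-2$, and extend them to Lie monomials by $|[\xi,\eta]|=|\xi|+|\eta|-2$. A \emph{word} is a product of Lie monomials. Its degree is the sum of their degrees, and its length is the number of generators in it. Let $\A_d$ be the $R$-span of the words of degree at most $d$. Then $[\A_d,\A_{d'}]\subseteq\A_{d+d'-2}$, so $\gr\A$ is a Poisson algebra with bracket of degree $-2$.

Let $\mathcal P$ be the symmetric algebra of the Lie algebra $\C[x,y]$, with generators written $p_\phi$, modulo the relation $p_1=1$. It is a Poisson algebra, graded by $\deg p_\phi=\deg\phi$.

\begin{prop}\label{filt}
We have $\A_d=0$ for $d<0$. There is a surjection of graded Poisson $R$-algebras $R\otimes\mathcal P\to\gr\A$ which sends $p_x,p_y$ to the classes of $t,\partial$.
\end{prop}
\begin{proof}
The terms containing $\sigma_2$ or $\sigma_3$ in (Y3) and (Y4) have lower degree than the others. So the classes of the generators satisfy the defining relations at $h=0$. Let $\mathfrak g$ be the Lie algebra defined by these relations, with $\psi_1$ kept as a central generator. In $\mathfrak g$, induction on $i$ gives
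\[
[\psi_i,e_j]=i(i-1)e_{i+j-2},\qquad[\psi_i,f_j]=-i(i-1)f_{i+j-2}.
\]
Hence $\mathfrak g$ is the sum of the subalgebra generated by the $e_j$, the span of the $\psi_j$, and the subalgebra generated by the $f_{j+1}$. Both subalgebras are quotients of $\nn$. The assignment
\[
e_j\mapsto xD^j,\qquad\psi_j\mapsto jD^{j-1},\qquad f_{j+1}\mapsto-yD^j
\]
respects the relations. By Lemma \ref{nil} it maps the three summands bijectively onto $x\C[x,D]$, $\C[D]$ and $y\C[y,D]$. So $\mathfrak g\cong\C[x,y]$, which gives the surjection.

For the first assertion, let $\A_{d,m}$ be spanned by the words of degree at most $d$ and length at most $m$. It is zero if $m<0$ or $d<-2m$. Consider the Poisson algebra
\[
\bigoplus_{d,m}\A_{d,m}/(\A_{d-1,m}+\A_{d,m-1}).
\]
In it $\{e_i,f_j\}=0$, and the $\psi_j$ are Poisson central by (Y1)--(Y4). So it is generated, as a commutative $R$-algebra, by the $\psi_j$ and two quotients of $\nn$. By Lemma \ref{nil} these lie in degrees $d\ge0$. Thus $\A_{d,m}=\A_{d-1,m}+\A_{d,m-1}$ for $d<0$. Induction on $m$ and then on $d$ gives $\A_{d,m}=0$ for $d<0$.
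\end{proof}

\begin{thm}[Etingof--Schedler \cite{ES}]\label{es}
Let $\mathfrak h=\C^{m-1}$ be the reflection representation of $S_m$. In the Poisson algebra $\C[\mathfrak h\oplus\mathfrak h^*]^{S_m}$, every homogeneous element of positive degree is a sum of Poisson brackets.
\end{thm}

\begin{prop}\label{trace}
$\B=R\cdot1+[\B,\B]$, where $[\B,\B]$ is the span of the commutators. In particular, at each $h$ there is at most one finite dimensional irreducible $\B$-module.
\end{prop}
\begin{proof}
Let $\mathcal Q\subseteq\mathcal P$ be the Poisson centraliser of $p_x,p_y$. Formula \eqref{proj}, read with Poisson brackets, defines a graded projection $\bar\pi:\mathcal P\to\mathcal Q$.

Give $\C[x_1,y_1,\dots,x_m,y_m]$ the bracket $\{y_i,x_j\}=m\delta_{ij}$. The map $p_\phi\mapsto\frac1m\sum_i\phi(x_i,y_i)$ is a Poisson surjection of $\mathcal P$ onto the $S_m$-invariants. It is bijective in each degree $d\le m$, because both sides have bases indexed by multisets of non-constant monomials in $x,y$ of total degree $d$. It is compatible with $\bar\pi$, so it maps $\mathcal Q$ onto the translation invariant part, which is $\C[\mathfrak h\oplus\mathfrak h^*]^{S_m}$. Taking $m\ge d$ in Theorem \ref{es}, we get $\mathcal Q_d\subseteq\{\mathcal Q,\mathcal Q\}$ for all $d>0$.

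The projection $\pi$ preserves each $\A_d$, and the surjection of Proposition \ref{filt} intertwines $\bar\pi$ with $\gr\pi$. So $\gr\B$ is the image of $R\otimes\mathcal Q$. It follows that
\[
\B\cap\A_d\subseteq[\B,\B]+\B\cap\A_{d-1}\qquad(d>0).
\]
As $\A_0=R\cdot1$, the first assertion follows. The second holds because characters of non-isomorphic finite dimensional irreducible modules are linearly independent.
\end{proof}

\subsection{The admissible parameters}
\begin{thm}\label{param}
Suppose that $\B$ has a finite dimensional irreducible module $U$ at $h$. Then, up to order, either $h_1=1$, or $h=(a,b,-a-b)$ with coprime integers $a,b\ge2$.
\end{thm}
\begin{proof}
For any non-zero finite dimensional $\B$-module $U$, put
\[
\Theta(s)=\tr_U\exp(sH)/\dim U.
\]
This function is entire, and $\Theta(0)=1$. By Proposition \ref{trace}, its Taylor coefficients are the values at $h$ of polynomials which do not depend on $U$. The same is then true for $\log\Theta$.

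Write $\log\varsigma(s)=\sum_{k\ge1}\beta_ks^{2k}$. The product formula for $\sinh$ gives $|\beta_k|\ge k^{-1}(2\pi)^{-2k}$. Define polynomials $P_k(h)$ by
\[
K_h(w):=\cosh w+\frac12-\frac{\sum_{i=1}^3\sinh((h_i+\frac12)w)}{2\sinh(w/2)}=\sum_{k\ge1}P_k(h)\frac{w^{2k}}{(2k)!}.
\]
Summing geometric series, we find
\begin{align}
K_h(w)&=\sum_{j=1}^{a-1}\big(\cosh((h_2+j)w)-\cosh((j+1)w)\big)&&\text{if }h_1=a\in\N,\label{K1}\\
K_h(w)&=\cosh w+\sum_{j=0}^{m-1}\cosh(jw)-\sum_{j=0}^m\cosh((h_2-j)w)&&\text{if }-h_1=m\in\Z_+.\label{K2}
\end{align}

\noindent{\bf Claim 1:} $\log\Theta(s)=cs+\sum_{k\ge1}\beta_kP_k(h)s^{2k}$ for some $c\in\C$.

Let $h=(a,b,-a-b)$ with $a,b\in\N$ coprime. The space $U_{a,b}$ from the proof of Proposition \ref{cat} is a $\B$-module at $h$, on which $H=\psi_2/2$. By \eqref{low} and \eqref{qcat}, its function $\Theta$ is $e^{cs}\prod_{j=1}^{a-1}\varsigma((b+j)s)/\varsigma((j+1)s)$. By \eqref{K1} the claim holds for this module. These points $h$ are Zariski dense, so the polynomials which give the coefficients of order at least $2$ on the two sides coincide.

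\noindent{\bf Claim 2:} Some $h_i$ is an integer.

Since $\log\Theta$ is holomorphic near $0$, Claim 1 gives $|P_k(h)|\le M^k$ for some $M$. So $K_h$ is entire. The absence of a pole at $w=2\pi\ii$ means that $\sum_i\sin(2\pi h_i)=0$. As $\sum h_i=0$, this sum equals $-4\prod_i\sin(\pi h_i)$. The claim follows.

Now let $U$ be irreducible. The operator $\ad H$ is diagonalisable on $\B$ with integer eigenvalues. So the eigenvalues of $H$ on $U$ lie in one coset of $\Z$, and $\Theta(2\pi\ii)\ne0$.

\noindent{\bf Case 1:} No $h_i$ lies in $\N$. We may assume $h_1=-m$ with $m\in\Z_+$. By \eqref{K2} and Claim 1,
\[
\Theta(s)\prod_{j=0}^m\varsigma((h_2-j)s)=e^{cs}\varsigma(s)\prod_{j=0}^{m-1}\varsigma(js).
\]
The right side vanishes at $2\pi\ii$, so some $h_2-j$ is a non-zero integer. Then all $h_i$ are non-positive integers, and so $h=0$. But then $h_2-j=0$, a contradiction.

\noindent{\bf Case 2:} $h_1=a\in\N$. We may assume $a\ge2$. By \eqref{K1} and Claim 1,
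\[
\Theta(s)\prod_{j=2}^{a}\varsigma(js)=e^{cs}\prod_{j=1}^{a-1}\varsigma((h_2+j)s).
\]
The left side vanishes to order $a-1$ at $2\pi\ii$. So $h_2+1,\dots,h_2+a-1$ are non-zero integers, and therefore $h_2\ge0$ or $h_3\ge0$. After reordering, $h_2=b\in\Z_+$. Suppose that $d=\gcd(a,b)>1$. At $2\pi\ii/d$ the left side vanishes to order at least $a/d$, and the right side to order $a/d-1$. This is absurd. So $\gcd(a,b)=1$, and either $b=1$ or $b\ge2$, as required.
\end{proof}

\subsection{Final result: Cuspidal case}
\begin{thm}\label{cuspthm}
Two irreducible cuspidal $Y$-modules with the same value of $\psi_1$ and the same support are isomorphic. Every irreducible cuspidal module is one of the modules $V_i(u)$, $C(u)$ in Theorem \ref{main}.
\end{thm}
\begin{proof}
Rescaling preserves the two families, up to a change of $u$ and a diagonal change of basis. By Lemma \ref{level} we may thus assume $\psi_1=1$.

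Let $V,V'$ have the same support, and apply a shift for which Proposition \ref{red} holds for both. Then $V\cong t^\nu\C[t^{\pm1}]\otimes U$ and $V'\cong t^{\nu'}\C[t^{\pm1}]\otimes U'$. By Proposition \ref{trace}, $U\cong U'$. The supports still agree and $\psi_2=2(t\partial+H)$, so $\nu-\nu'\in\Z$. Hence $V\cong V'$ over $\A$, and over $Y$ by Proposition \ref{red}(1).

By Theorem \ref{param}, either some $h_i=1$, or up to order $h=(a,b,-a-b)$ with coprime $a,b\geq2$. By \eqref{low}, the corresponding modules $V_i(u)$ or $C(u)$ have $\psi_1=1$, and their supports run through all cosets of $2\Z$. So one of them is isomorphic to $V$.
\end{proof}

\section{Non-cuspidal $Y$-modules}\label{noncusp}
\subsection{Highest weight modules}
\begin{definition}
A $Y$-module is a highest (respectively lowest) weight module if it is generated by a common eigenvector of the $\psi_j$ which is killed by all $e_j$ (respectively all $f_j$).
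\end{definition}
An irreducible module of either kind is determined by the eigenvalue of $\sum\psi_jz^{-j-1}$ on this vector. The Harish-Chandra modules among them correspond to rational functions; see \cite{T}. We shall not need this description.

\subsection{Final result: Non-cuspidal case}
\begin{thm}\label{hw}
An irreducible Harish-Chandra $Y$-module $V$ which is not cuspidal is a highest or lowest weight module.
\end{thm}
\begin{proof}
By Lemma \ref{dich}, one of $e_0,f_0$ is locally nilpotent. Suppose it is $e_0$. The elements $e_0,\psi_2,f_2$ form an $\mathfrak{sl}_2$-triple. Hence, for a vector $v$ of weight $w$,
\[
f_2^ke_0^kv\equiv(-1)^kk!\,w(w+1)\cdots(w+k-1)\,v\pmod{e_0V}.
\]
The left side is zero for large $k$. So $v\in e_0V$ unless $-w\in\Z_+$, and $e_0:V_n\to V_{n+1}$ is onto for all large $n$. The dimensions of the $V_n$ then stabilise, and these maps are eventually bijective. Local nilpotence now forces $V_n=0$ for large $n$. A common eigenvector of the $\psi_j$ in the top weight space is killed by all $e_j$.

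If $f_0$ is locally nilpotent, use the triple $e_2,\psi_2,f_0$ in the same way.
\end{proof}

Theorem \ref{main} follows from Proposition \ref{cat} and Theorems \ref{cuspthm} and \ref{hw}.

\section{Applications and remarks}\label{appl}
\subsection{Quantum toroidal $\mathfrak{gl}_1$}
Let $q_1q_2q_3=1$ with all $q_i\ne1$, and put $G(z,w)=\prod_i(z-q_iw)$. The algebra $\E$ \cite{FFJMM,T} is generated by the coefficients of $E(z)=\sum_{k\in\Z}E_kz^{-k}$, $F(z)=\sum_{k\in\Z}F_kz^{-k}$ and $\Psi^\pm(z)=\sum_{k\ge0}\Psi_k^\pm z^{\mp k}$. The $\Psi_k^\pm$ commute, the $\Psi^\pm_0$ are central and invertible, and
\begin{gather*}
G(z,w)X(z)E(w)=-G(w,z)E(w)X(z)\qquad(X=E,\Psi^\pm),\\
G(w,z)X(z)F(w)=-G(z,w)F(w)X(z)\qquad(X=F,\Psi^\pm),\\
G(1,1)[E(z),F(w)]=\big(\Psi^+(z)-\Psi^-(z)\big)\sum_{k\in\Z}(z/w)^k,\\
\Sym\,z_2z_3^{-1}[X(z_1),[X(z_2),X(z_3)]]=0\qquad(X=E,F).
\end{gather*}
Define $E[\Phi]$ and $F[\Phi]$ for Laurent polynomials as before. The relations among the $E_k$ say that $E[G(z_1,z_2)S]=0$ and $E[\omega S]=0$ for symmetric $S$, where
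\[
\omega=z_2/z_3-z_3/z_2-z_1/z_2+z_2/z_1.
\]
Give $E_k,F_k,\Psi^\pm_k$ the degrees $1,-1,0$. A Harish-Chandra $\E$-module is a $\Z$-graded module with finite dimensional components. Irreducibility is meant in the graded sense.

\emph{Assume that $q_1,q_2$ generate a torsion-free subgroup of $\C^*$.} Then we can choose $h$ with $q_i=e^{h_i}$ such that the group $L=\Z h_1+\Z h_2$ meets $2\pi\ii\Z$ only in $0$. We can also choose $\Pi\subset\C$ with $\Pi+L=\Pi$ such that $\exp:\Pi\to\C^*$ is bijective. Put
\[
[w]=2\sinh(w/2),\qquad Z(w)=[w]^{-1}\prod_i[w+h_i],\qquad\Upsilon(\Phi)=\Sym\Big(\Phi\prod_{i<j}Z(u_i-u_j)\Big),
\]
where $z_i=e^{u_i}$. We have $\Upsilon(G(z_1,z_2))=0$ and $\Upsilon(\omega)=0$. These are the standard identities behind the homomorphism to the shuffle algebra \cite{Ne}.

In \eqref{de}--\eqref{dp}, replace each linear factor $w$ inside the products by $[w]$. Replace $x_k^j$, $(x_k-h_1)^j$ and $-h_1^{-2}$ by $e^{jx_k}$, $e^{j(x_k-h_1)}$ and $[h_1]^{-2}$. Read the resulting formulas as actions of $E_j$, $F_j$ and $\Psi^\pm(e^z)$. The proofs of Proposition \ref{gklo} and of the irreducibility in Proposition \ref{cat} apply, with $Z$ in place of $\zeta$ and with the two identities just quoted. We obtain irreducible Harish-Chandra $\E$-modules $\widetilde V_i(u)$ and $\widetilde C(u)$, on which $\Psi_0^+=1$.

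\begin{thm}\label{tor}
Under the above assumption, an irreducible Harish-Chandra $\E$-module is a highest weight module, a lowest weight module, or one of the following, up to a shift of grading and an automorphism $(E,F,\Psi^\pm)\mapsto(E,cF,c\Psi^\pm)$:
\begin{itemize}
\item a vector representation $\widetilde V_i(u)$;
\item a module $\widetilde C(u)$, where up to order $q_1=p^a$ and $q_2=p^b$ with $p\in\C^*$ and coprime $a,b\ge2$.
\end{itemize}
In particular, if $q_1,q_2$ are multiplicatively independent, the second family does not occur.
\end{thm}

Fix an irreducible Harish-Chandra $\E$-module $V$. Then $\Psi_0^\pm$ are scalars, and $[\Psi_1^\pm,E_k]$ is a non-zero multiple of $E_{k\pm1}$, with a factor independent of $k$. So the kernel of $\phi\mapsto E[\phi]|_{V_n}$ is a cofinite ideal of $\C[z^{\pm1}]$, and the same holds for $F$. Therefore $E[\Phi]|_{V_n}$ depends only on finite jets of $\Phi$ at finitely many points. It makes sense for all $\Phi$ in
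\[
\OO_r=\prod_{p\in\Pi^r}\OO(p),\qquad\OO(p)=\C[[u_1-p_1,\dots,u_r-p_r]].
\]

\begin{lemma}\label{shuf}
If $r\le3$, $\Phi\in\OO_r$ and $\Upsilon(\Phi)=0$, then $E[\Phi]=0$ on $V$.
\end{lemma}
\begin{proof}
We may work with one $S_r$-orbit in $\Pi^r$. Let $M$ be the sum of the rings $\OO(p)$ over this orbit. The ring $\Lambda=M^{S_r}$ is a power series ring. Let $M'$ be the $\Lambda$-submodule generated by the elements $G(z_i,z_{i+1})S$, with $S$ invariant under $s_i=(i,i+1)$, and by $\omega$ if $r=3$. Approximating by Laurent polynomials and averaging, we see that $E[M']=0$. Also $\Upsilon(M')=0$. We show that the non-zero $\Lambda$-linear map $\Upsilon:M/M'\to\Lambda$ is injective.

For $\alpha,\beta\in\Pi$ write $\alpha\to\beta$ if $G(e^\alpha,e^\beta)=0$, that is, if $\alpha-\beta\in\{h_1,h_2,h_3\}$. There are no loops or $2$-cycles. If $p_i\ne p_{i+1}$ and there is no arrow $p_i\to p_{i+1}$, then $\OO(p)\subseteq\OO(s_ip)+M'$.

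\noindent{\bf Case 1:} The coordinates do not form a $3$-cycle. Order their values totally, so that $\alpha\to\beta$ implies $\alpha<\beta$. Then $M=\OO(p)+M'$ for the weakly increasing point $p$ of the orbit. Let $W$ be its stabiliser. Let $\theta$ be the product of the $G(z_i,z_j)$ with $i<j$ and $p_i=p_j$, which is a unit of $\OO(p)$. If $s_i\in W$ and $S\in\OO(p)$ is $s_i$-invariant, then $\theta S\in M'$. So every class in $M/M'$ is represented by $\theta$ times a $W$-alternating series. These series form a cyclic $\Lambda$-module. A non-zero map from a cyclic module to the domain $\Lambda$ is injective.

\noindent{\bf Case 2:} $p_1\to p_2\to p_3\to p_1$. Now $M$ has the $\Lambda$-basis $m_{ijk}$, where $m_{ijk}$ is the identity element of $\OO(p_i,p_j,p_k)$. Let $G_{ij}\in\Lambda$ be $G$ evaluated on the coordinates near $p_i$ and $p_j$. Then $G_{12},G_{23},G_{31}$ are pairwise coprime non-units, and the other three are units. Modulo $M'$,
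\[
G_{ij}m_{ijk}+G_{ji}m_{jik}\equiv0,\qquad G_{jk}m_{ijk}+G_{kj}m_{ikj}\equi0.
\]
So $m_{213},m_{321},m_{132}$ are non-unit multiples of $m_{123},m_{231},m_{312}$ respectively, and
\begin{equation}\label{kos}
G_{12}m_{123}\equiv(\text{unit})\,G_{31}m_{231}.
\end{equation}

Let $q,q',q''$ be the exponentials of $p_1-p_2$, $p_2-p_3$, $p_3-p_1$. The value of $\omega$ at $(p_1,p_2,p_3)$ is $(q'-q)(1+q'')$. As there is no torsion, $q,q',q''$ are not all equal and none of them is $-1$. After a cyclic relabelling, $\omega$ is thus non-zero at $(p_3,p_1,p_2)$. The relation $\omega\equiv0$ then shows that $m_{123}$ and $m_{231}$ generate $M/M'$. Their images under $\Upsilon$ are unit multiples of the coprime elements $G_{31}$ and $G_{12}$. So every relation between the images is a multiple of \eqref{kos}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tor}]
Following the idea of \cite{GTL}, we make $V$ into a $Y_h$-module. We may assume $\Psi_0^+=1$. On $V_n$ the series $\Psi^+-\Psi^-$ is killed by a non-zero polynomial. So $\Psi^\pm$ are the expansions of one rational function $\Psi$, regular and invertible at $0$ and $\infty$. Moreover
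\begin{equation}\label{EF}
G(1,1)\,[E[\phi],F[\chi]]=\sum_{p\in\Pi}\Res_{u=p}\phi(u)\chi(u)\Psi(e^u)\,du.
\end{equation}

For $\phi\in\OO_1$ put $\mathsf d[\phi]=\sum_{p\in\Pi}\Res_{v=p}\phi(v)\Psi(e^v)^{-1}d\Psi(e^v)$. On each joint generalised eigenspace, $\Psi$ is a scalar rational function times the exponential of a nilpotent rational function. So the residues of $\Psi^{-1}d\Psi$ there are integers, with sum zero. Hence
\[
\langle\phi\rangle=\exp\mathsf d[\log\phi]
\]
is independent of the choice of logarithms and multiplicative in $\phi$. It is defined on $V_n$ whenever $\phi$ is non-zero at the poles of this differential form.

The logarithmic derivative of the relation between $\Psi$ and $E$ gives $[\mathsf d[\phi],E[\chi]]=E[\chi\sum_i(\phi(v-h_i)-\phi(v+h_i))]$. Therefore
\begin{equation}\label{conj}
\langle\phi\rangle E[\chi]\langle\phi\rangle^{-1}=E\Big[\chi(v)\prod_i\frac{\phi(v-h_i)}{\phi(v+h_i)}\Big].
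\end{equation}
The same holds for $F$, with the inverse factor.

Let $\gamma(w)=\Gamma(1+w/2\pi\ii)$, so that $\gamma(w)\gamma(-w)=1/\varsigma(w)$. It is holomorphic and non-zero at each point of $\Pi-\Pi$. Applying $\langle\,\cdot\,\rangle$ in the variable $v$, put
\[
\psi(u)=\langle u-v\rangle,\qquad T^\pm(u)=\langle\gamma(\pm(u-v))\rangle,\qquad\kappa=\langle e^{-v/2}\rangle.
\]
On each $V_n$ the function $\psi(u)$ is rational, has its poles in $\Pi$, and equals $1$ at $\infty$. Its expansion defines commuting operators $\psi_j$. The functions $T^\pm$ are holomorphic and invertible at the points of $\Pi$. By \eqref{conj}, $\kappa$ commutes with $\E$, so it is a scalar. Comparing logarithmic derivatives and values at $\infty$ gives $\Psi(z)=\langle z-e^v\rangle$. Hence
\begin{equation}\label{pP}
\psi(u)=\kappa\,\Psi(e^u)T^+(u)T^-(u).
\end{equation}
Put $\rho(w)=\prod_i\gamma(w+h_i)/\gamma(w-h_i)$, and define
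\[
e[\phi]=E[\phi T^+],\qquad f[\phi]=\sigma_3^{-1}\kappa\rho(0)G(1,1)\,F[\phi T^-].
\]
Here the operator coefficients of $T^\pm$ are placed to the right of $E$ and $F$.

\noindent{\bf Claim:} These operators satisfy (Y1)--(Y5).

Formula \eqref{conj} for $\phi=u-v$ gives \eqref{pe}, and similarly for $f$. By \eqref{conj} again, moving $T^+(u)$ to the right past $F$ in the variable $v$ produces the factor $\rho(u-v)^{-1}$. Moving $T^-(v)$ past $E$ in the variable $u$ produces the same factor. So \eqref{EF} and \eqref{pP} give
\[
[e_i,f_j]=\sigma_3^{-1}\sum_p\Res_{u=p}u^{i+j}\psi(u)\,du=\psi_{i+j}.
\]
In the same way $e[\Phi]=E[\Phi\prod_{i<j}\rho(u_i-u_j)\prod_iT^+(u_i)]$. The last product is symmetric, and
\[
\frac{\rho(w)Z(w)}{\zeta(w)}=\frac1{\varsigma(w)\prod_i\gamma(w-h_i)\gamma(-w-h_i)}
\]
is even. By Lemma \ref{shuf}, $e[\Phi]=0$ whenever $\Phi$ has at most three variables and $\Sym(\Phi\prod_{i<j}\zeta(u_i-u_j))=0$. We saw in Proposition \ref{gklo} that this covers \eqref{ee}. The $F_k$ satisfy the relations of the $E_k$ in the opposite algebra, and the formula for $f[\Phi]$ contains $\rho(u_j-u_i)$ in place of $\rho(u_i-u_j)$. So the same argument applies to $f$, and the claim is proved.

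The construction can be undone. On each $V_n$ we have $\mathsf d[\phi]=\sum_p\Res_p\phi\,\psi^{-1}d\psi$. So $\kappa$ and the coefficients of $T^\pm$ and $\Psi$ are determined by the $\psi_j$ and lie in the algebra they generate. Then $E[\phi]=e[\phi(T^+)^{-1}]$, and similarly for $F$. The operator equal to $\psi_2-2n$ on $V_n$ therefore commutes with $\E$ and is a scalar. Hence $V$ is an irreducible Harish-Chandra $Y$-module, and this structure determines the action of $\E$.

If the grading of $V$ is bounded on one side, then $V$ is a highest or lowest weight $\E$-module. Otherwise, by Theorem \ref{main}, it is $V_i(u)$ or $C(u)$ as a $Y$-module. Since $e[\phi]$ depends only on jets at points of $\Pi$, formula \eqref{de} shows that $u\in\Pi$. Apply the construction to $\widetilde V_i(u)$ or $\widetilde C(u)$ respectively. The resulting irreducible $Y$-module is cuspidal by Theorem \ref{hw}, and $\psi(z)$ acts on it by \eqref{dp}. By Theorem \ref{cuspthm} it is isomorphic to $V$ over $Y$, and hence over $\E$.
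\end{proof}

\subsection{Remarks}
\begin{remark}
At $h=(1,-1,0)$, Theorem \ref{main} leaves two cuspidal families, the density modules for differential operators and their duals. This recovers Su's theorem for $\mathcal W_{1+\infty}$ \cite{Su}. In that theorem and in Mathieu's, irreducible modules without a highest or lowest weight have multiplicity one. The deformed algebras behave differently: at $h=(2,3,-5)$, for example, $C(u)$ has multiplicity two.
\end{remark}

\begin{remark}
The absence of torsion was used to choose $\Pi$ and in Lemma \ref{shuf}. We make no claim about $\E$ when the group generated by $q_1,q_2$ contains a non-trivial root of unity.
\end{remark}

\end{document}
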